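\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\dirty}{\mathbf{1}_{\mathrm{dirty}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}

\title{Beating Cutting Planes for Finite Sum Optimization\\ via Posterior Averaging}
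\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cutting plane methods minimize an average of $n$ black-box convex functions on $\R^d$ to high accuracy with $\tO(nd)$ queries to the summands. Variance reduction saves a $\sqrt n$ factor over full gradient methods, but its rates depend polynomially on a condition number or on the accuracy. We show that the same saving is available without any such dependence.
\begin{enumerate}
\item \textbf{Finite sum optimization.} A randomized algorithm minimizes any average of $n$ Lipschitz convex functions to accuracy $\eps$ with
\[\big(d\sqrt n+nd^{2/3}\big)\cdot\mathrm{polylog}(nd/\eps)\]
first-order queries. This saves a factor of $\min(\sqrt n,d^{1/3})$, up to logarithms, for all $n$ and $d$.
\item \textbf{Convex feasibility.} The same bound holds for approximately finding a common point of $n$ convex sets given by separation oracles, and for minimizing a maximum of $n$ convex functions.
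\item \textbf{Lower bounds.} Deterministic algorithms for finite sums need $\tOm(nd)$ queries, as do randomized algorithms for minimax finite sums, so cutting plane methods are nearly optimal in both cases. Randomized algorithms for finite sums need $\tOm(n\sqrt d)$ queries.
\end{enumerate}
Our upper bounds concern query complexity; the algorithms are not computationally efficient.
\end{abstract}

\tableofcontents

\section{Introduction}

We study how many oracle queries are needed to solve the finite sum problem
\begin{equation}\label{eq:fs}
\min_{x\in\R^d,\ \norm x\le1}F(x):=\frac1n\sum_{i\in[n]}f_i(x),\quad\text{for convex, $1$-Lipschitz }f_i,
\end{equation}
and its feasibility and minimax counterparts. For a single function there are two classical high-accuracy rates. Accelerated gradient descent uses $\tO(\sqrt\kappa)$ queries when the function is smooth and strongly convex with condition number $\kappa$. Cutting plane methods use $\tO(d)$ queries with no further assumption \cite{NY83,Vai96,LSW15}. Running either method on $F$ multiplies its cost by $n$.

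For the first rate, this overhead can be reduced to $\sqrt n$ \cite{All17}. Jin, Sidford and Tian \cite{JST22} give a general form of this principle. For both finite sums and minimax finite sums, their cost is $\sqrt n$ times the average accelerated rate of a summand, up to logarithms and an additive $n$. This paper asks whether the second rate admits the same reduction. The answer is yes for randomized minimization with $n\le d^{2/3}$, and a polynomial saving persists for all larger $n$. The answer is no for deterministic algorithms, and no for minimax problems.

\subsection{Finite sum optimization}

Section~\ref{sec:fs} treats \eqref{eq:fs}, where a query returns the value and a subgradient of one summand.

\paragraph{Our results.} Our main theorem is the following.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:fs}]\label{thm:fsintro}
A randomized algorithm finds an $\eps$-minimizer of \eqref{eq:fs} with probability at least $\frac23$, using $\tO(d\sqrt n+nd^{2/3})$ queries.
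\end{theorem}

For $n\le d^{2/3}$, the average summand is queried $\tO(d/\sqrt n)$ times. This is fewer queries than are needed to minimize that summand by itself. For smooth, strongly convex sums in this range, Theorem~\ref{thm:fsintro} and the known accelerated rate together give $\tO(n+\sqrt n\min(\sqrt\kappa,d))$.

\paragraph{Our approach.} We merge the summands into at most $d^{2/3}$ groups and add one epigraph variable per group. This at most doubles the dimension, and reduces \eqref{eq:fs} to the feasibility problem of Section~\ref{ssec:feasintro}.

\paragraph{Prior work.} Woodworth and Srebro \cite{WS16} determined the complexity of finite sums in sufficiently high dimension, and \cite{JST22} sharpened the upper bound for non-uniform smoothness. Those rates are polynomial in $\kappa$ or $1/\eps$. The closest condition-free result is by Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJLPY22}, who also use an epigraph formulation. They need $\tO(\sum_id_i)$ queries when $f_i$ depends on $d_i$ coordinates, which is $\tO(nd)$ in general. Sparsification applies to structured summands such as norms when $n\gg d$ \cite{JLLS23}. We know of no published high-accuracy bound polynomially below $nd$ for general convex summands.

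\subsection{Convex feasibility}\label{ssec:feasintro}

Section~\ref{sec:feas} treats convex sets $K_1,\dots,K_n\subseteq\R^d$, each with its own separation oracle, whose intersection contains a ball of radius $\eps$ inside the unit ball.

\paragraph{Our results.} Theorem~\ref{thm:fsintro} is a consequence of the next statement.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:feas}]
A randomized algorithm finds a point within distance $\eps$ of every $K_i$ with probability at least $\frac23$, using $\tO(d\sqrt n+nd^{2/3})$ queries.
\end{theorem}

\paragraph{Our approach.} A cutting plane method pays $n$ queries per cut when each iterate violates only one set. We show that if cuts remain this hard to find, then an average of the iterates is nearly feasible. By minimax duality, we may assume that a feasible point $X$ is drawn from a known prior. Our iterates are the posterior means $z$ of $X$. The proof has three parts.
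\begin{enumerate}
\item \emph{Cuts near the mean are few.} For any prior, only $\tO(d)$ observations, in expectation, substantially change a one-dimensional marginal of the posterior (Lemma~\ref{lem:info}). The posterior need not be log-concave, so we use a transport potential in place of volume.
\item \emph{Accepted queries certify a margin.} We maintain an increasing Euclidean norm in which $z$ has total squared movement about $d$, and in which Gaussian perturbations of length about $1$ stay near the mean in the above sense. If $K_i$ accepts several such perturbations, it contains a ball of radius about $1/\sqrt d$.
\item \emph{Errors cancel, while margins add.} If $K_i$ rejects, we follow the posterior mean until it enters $K_i$. Whenever this has expected squared displacement above a threshold $\gamma$, we do it at once, at a total cost of $\tO(d/\gamma)$. Otherwise we make a pass over all $n$ sets. Over $k$ passes, a feedback rule keeps the summed displacement for each set near $\sqrt{k\gamma}$, while its margins sum to about $k/\sqrt d$.
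\end{enumerate}
So $k\approx\gamma d$ passes suffice. The cost $d/\gamma+n\gamma d$ is of order $d\sqrt n$ at $\gamma=1/\sqrt n$. We also discard passes that contain a very large displacement, which requires $k\gtrsim n$. This is the source of the threshold $n\le d^{2/3}$.

\paragraph{Prior work.} Clarkson's algorithm \cite{Cla95} avoids working with most constraints, but still makes order $nd$ violation tests. For minimizing a maximum of $n$ Lipschitz functions, \cite{CJJS21,ACJJS21} developed dimension-free methods reaching $\tO(n\eps^{-2/3}+\eps^{-2})$ queries.

\subsection{Lower bounds}

Section~\ref{sec:lower} shows the limits of Theorem~\ref{thm:fsintro}.

\paragraph{Our results.} All three of the following bounds hold at accuracy $1/\poly(n,d)$.

\begin{theorem}[informal, cf.\ Theorems~\ref{thm:det}, \ref{thm:rand} and~\ref{thm:mm}]
Deterministic algorithms for \eqref{eq:fs} need $\Omega(nd/\log d)$ queries, and randomized ones need $\tOm(n\sqrt d)$. Randomized algorithms for strongly convex-concave finite sums with bilinear coupling need $\tOm(nd)$ queries.
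\end{theorem}

The first and last bounds are nearly attained by cutting plane methods (see \cite{JLSW20} for saddle points). We do not determine the randomized complexity of \eqref{eq:fs}: it lies between $\tOm(d+n\sqrt d)$ and $\tO(d\sqrt n+nd^{2/3})$. We also leave open whether our upper bound can be attained in polynomial time.

\paragraph{Our approach.} The first two bounds spread a chain of constraints across the summands. The third splits one matrix into $n$ random shares.

\paragraph{Prior work.} Such chains, and the idea of giving each new link to summands that a deterministic algorithm has just skipped, come from \cite{WS16}, where the dimension is at least of the order of the number of queries. Our randomized bound also adapts the ``wall'' of \cite{BJLLS19}. Our minimax bound is a reduction to \cite{BHSW20}.

\subsection{Additional related work}

\paragraph{Bayesian analyses.} Passing to a prior is Yao's principle \cite{Yao77}. It gave non-constructive upper bounds for bandit convex optimization in \cite{BDKP15,BE16}.

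\paragraph{Related techniques.} Our transport potential is a version, for measures, of the Gaussian smoothing and mean width potentials in \cite{ALST14,BKLLS20}. Our norm is modeled on the $\ell_1$ Lewis position \cite{Lew78}. Moving a mean by a linear tilt is the basic step of stochastic localization \cite{Eld13}. Our offsets are a form of error feedback \cite{SCJ18}, which we analyze with the hyperbolic cosine potential of \cite{Pin94}.

\section{Preliminaries}

\paragraph{General notation.} The symbols $\tO$ and $\tOm$ suppress factors polylogarithmic in $n$, $d$ and $1/\eps$. We write $\norm\cdot$ for the Euclidean or operator norm, $\B$ for the unit ball, $\norm v_H:=\sqrt{v^\top Hv}$, and $t_+:=\max(t,0)$.

\paragraph{Complexity model.} Each oracle is a fixed function of its query. We count queries only, and allow arbitrary computation between them. All selections below are understood to be measurable.

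\paragraph{Transport.} For finitely supported distributions $\pi,\pi'$ on $\R^d$ and $g\in\R^d$, let
\[\Delta_g(\pi,\pi'):=\max_{\phi:\R\to\R\ 1\text{-Lipschitz}}\ \E_{\pi'}\phi(\ip gX)-\E_\pi\phi(\ip gX).\]
For $A\succ0$, let $\W(\pi,A)$ be the supremum of $\E\ip\theta X$ over couplings of $\theta\sim\N(0,A)$ and $X\sim\pi$. The independent coupling shows $\W\ge0$. The following is the semi-discrete case of Brenier's theorem \cite[Chapter 2]{Vil03}.

\begin{fact}\label{fact:ot}
Let $\pi$ have finite support $S$. For $\psi:S\to\R$, let $\psi^*(\theta):=\max_{u\in S}\ip\theta u-\psi(u)$, with maximizer $X_\theta$. Every $\pi'$ supported in $S$ satisfies $\W(\pi',A)\le\E_{\pi'}\psi+\E\psi^*(\theta)$, where $\theta\sim\N(0,A)$. There is a $\psi$ for which $X_\theta\sim\pi$, and for this $\psi$ equality holds at $\pi'=\pi$.
\end{fact}

\paragraph{Martingales.} We use the weak-type inequalities of Doob and Burkholder.

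\begin{fact}\label{fact:mart}
Let $M_t$ be a martingale in $\R^d$ with $\sup_t\E\norm{M_t}\le\Lambda$. For an absolute constant $C$ and all $u>0$,
\[\Pr\Big[\sup_t\norm{M_t}\ge u\Big]\le\frac\Lambda u,\qquad\Pr\Big[\sum_t\norm{M_t-M_{t-1}}^2\ge u^2\Big]\le\frac{C\Lambda}u.\]
\end{fact}
\begin{proof}
The first bound is Doob's. The second is in \cite{Bur66} for $d=1$. In general, apply that case to $\ip G{M_t}$ for an independent $G\sim\N(0,I)$. By the Paley--Zygmund inequality, this retains half of the sum of squares with conditional probability at least $\frac1{12}$.
\end{proof}

\paragraph{Rank-one updates.} We also use the usual determinant argument.

\begin{fact}\label{fact:det}
Let $A_0=I$ and $A_t=A_{t-1}+g_tg_t^\top$ for $t\in[U]$, where $\norm{g_t}\le G$, $g_t^\top A_{t-1}^{-1}g_t\ge\eta^2$ and $\eta\le1\le G$. Then $U=O(d\eta^{-2}\log(2G/\eta))$.
\end{fact}
\begin{proof}
Rearrange $(1+\eta^2)^U\le\det A_U\le(1+UG^2/d)^d$.
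\end{proof}

\section{Convex feasibility}\label{sec:feas}

Our goal in this section is a point within distance $\eps\le\frac12$ of each of $K_1,\dots,K_n$, in the following setting.

\begin{assumption}\label{ass:feas}
The sets $K_i\subseteq\R^d$ are closed and convex, and $x_\star+\eps\B\subseteq\B\cap\bigcap_iK_i$ for some $x_\star$. On query $x$, the oracle for $K_i$ reports that $x\in K_i$, or returns a unit vector $g$ with $\ip g{u-x}\ge0$ for all $u\in K_i$.
\end{assumption}

We proceed in four stages.
\begin{enumerate}
\item Section~\ref{ssec:setup} passes to a Bayesian problem and develops the geometry of its posteriors.
\item Section~\ref{ssec:alg} describes the algorithm.
\item Section~\ref{ssec:conv} bounds its cost and its accumulated errors.
\item Section~\ref{ssec:main} deduces Theorem~\ref{thm:feas}.
\end{enumerate}
Throughout, $C_0$ is a sufficiently large absolute constant, and
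\[r:=\frac\eps{10},\qquad\ell:=\Big\lceil C_0\log\frac dr\Big\rceil,\qquad\sigma:=\frac1{\ell\sqrt d}.\]

\subsection{Setup}\label{ssec:setup}

\begin{definition}[Bayesian instance]
A Bayesian instance is a random tuple $(X,\{K_i,\Or_i\}_{i\in[n]})$ with a known, finitely supported law, where $X\in\B$ and each $K_i$ is closed and convex. On query $x$, the oracle $\Or_i$ either \emph{accepts}, in which case $x\in K_i$, or \emph{rejects} and returns a unit vector $g$ with $\ip g{X-x}\ge r$.
\end{definition}

\begin{lemma}\label{lem:yao}
Suppose that for every Bayesian instance, some $T$-query algorithm outputs a point within distance $r$ of every $K_i$ with probability at least $\frac34$. Then a single $T$-query algorithm, on every input satisfying Assumption~\ref{ass:feas}, outputs a point within distance $\eps$ of every $K_i$ with probability at least $\frac23$.
\end{lemma}
\begin{proof}
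We wrap the given oracles. A query with $\norm x>2$ is rejected with $-x/\norm x$. Any other query is rounded to a fixed finite $r$-net of $2\B$, and a returned vector is rounded to a fixed finite $r$-net of the unit sphere. Every wrapped rejection satisfies $\ip g{x_\star-x}\ge\eps-4r\ge r$.

The set $\mathcal T$ of possible tuples of wrapped oracles is finite. For each tuple, let $X$ be the point $x_\star$ of some input that produces it, and let $\widehat K_i$ be the closed convex hull of the points accepted by its $i$th oracle. Then $\widehat K_i\subseteq K_i+r\B$ for every input producing the tuple. Moreover, every distribution on $\mathcal T$ gives a Bayesian instance with sets $\widehat K_i$.

Call an output successful if it is within distance $r$ of every $\widehat K_i$. The vectors of success probabilities of randomized $T$-query algorithms form a convex subset of $\R^{\mathcal T}$. If this subset missed $[\frac23,\infty)^{\mathcal T}$, a separating hyperplane would give a distribution on $\mathcal T$ under which no algorithm succeeds with probability above $\frac23$. This contradicts the hypothesis.
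\end{proof}

From now on we fix a Bayesian instance. For a posterior law $\pi$ of $X$, define
\[z_\pi:=\E_\pi X,\qquad s_\pi(g):=\E_\pi|\ip g{X-z_\pi}|+r\norm g,\qquad Z_\pi:=\{v:|\ip gv|\le s_\pi(g)\text{ for all }g\}.\]
The set $Z_\pi$ is a symmetric convex body.

\begin{definition}[Informative update]
An update of the posterior from $\pi$ to $\pi'$ is \emph{informative} if $\Delta_g(\pi,\pi')\ge s_\pi(g)/\ell$ for some $g\ne0$.
\end{definition}

\begin{lemma}\label{lem:reject}
If an observation includes the rejection of a point $x\in z_\pi+\frac14Z_\pi$, then the resulting update from $\pi$ to $\pi'$ is informative.
\end{lemma}
\begin{proof}
Let $g$ be the returned vector, $V:=\ip g{X-z_\pi}$ and $m:=\E_\pi|V|$. Under $\pi'$ we have $V\ge v:=\frac{3r-m}4$ almost surely, so $\Delta_g(\pi,\pi')\ge\E_\pi(v-V)_+$. As $\E_\pi V=0$, this expectation is at least $v$. It is also at least $\E_\pi(-V)_+-\frac m4=\frac m4$. Hence it is at least $\frac15v+\frac45\cdot\frac m4=\frac3{20}s_\pi(g)$.
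\end{proof}

The next lemma takes the place of the volume argument in a cutting plane method.

\begin{lemma}[Few informative updates]\label{lem:info}
Let $\pi_0,\pi_1,\dots$ be the posterior laws of $X$ along any filtration. The expected number of informative updates is $O(d\ell^7)$.
\end{lemma}
\begin{proof}
We maintain a matrix $A$, initially $I$, and track the potential $\W(\pi_t,A)$. It is nonnegative and starts at most at $\sqrt d$.

For each informative update from $\pi$ to $\pi'$, choose a witness $g$, scaled so that $\Delta_g(\pi,\pi')=1$. Then $s_\pi(g)\le\ell$ and $\norm g\le\ell/r$. Call the update \emph{new} if $g^\top A^{-1}g>\ell^{-4}$, and in that case add $gg^\top$ to $A$. Otherwise call it \emph{old}. By Fact~\ref{fact:det}, there are $O(d\ell^5)$ new updates. Below, $V(u):=\ip g{u-z_\pi}$, so $|V|\le2\norm g$ on $\B$.

\paragraph{New updates.} A sample of $\N(0,A+gg^\top)$ can be written as $\theta+Ng$, with independent $\theta\sim\N(0,A)$ and $N\sim\N(0,1)$. Under any coupling with $X\sim\pi'$,
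\[\E[N\ip gX]=\E[NV(X)]\le\ell\,\E_{\pi'}|V|+2\norm g\,\E(|N|-\ell)_+\le\ell\,(s_\pi(g)+1)\le2\ell^2.\]
Here we used $\E_{\pi'}|V|\le\E_\pi|V|+1$ and $2\E(|N|-\ell)_+\le r$. Therefore
\begin{equation}\label{eq:new}
\W(\pi',A+gg^\top)\le\W(\pi',A)+2\ell^2.
\end{equation}

\paragraph{Old updates.} Let $\psi$ be given by Fact~\ref{fact:ot} for $(\pi,A)$, and put $\mathcal L(\pi'):=\E_{\pi'}\psi+\E\psi^*(\theta)$. Every update, informative or not, satisfies $\W(\pi',A)\le\mathcal L(\pi')$. We claim that an old update satisfies
\begin{equation}\label{eq:old}
\W(\pi',A)\le\mathcal L(\pi')-\tfrac12.
\end{equation}
Let $\phi$ attain $\Delta_g(\pi,\pi')=1$, and set $\chi(u):=\psi(u)-\phi(\ip gu)$. Since $\phi(\ip gu)\le\phi(\ip g{X_\theta})+|\ip g{u-X_\theta}|$,
\begin{align*}
\chi^*(\theta)-\phi(\ip g{X_\theta})&\le\max_\pm\big\{\psi^*(\theta\pm g)\mp\ip g{X_\theta}\big\}\\
&\le\psi^*(\theta)+\max_\pm\big\{\pm\ip g{X_{\theta\pm g}-X_\theta}\big\}\le\psi^*(\theta)+\ip g{X_{\theta+g}-X_{\theta-g}}.
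\end{align*}
The second inequality holds because $X_{\theta\pm g}\in\partial\psi^*(\theta\pm g)$. The third holds because both terms in the maximum are nonnegative, by monotonicity of $\partial\psi^*$. Applying Fact~\ref{fact:ot} to $\chi$ and using $X_\theta\sim\pi$ gives
\[\W(\pi',A)\le\mathcal L(\pi')-1+\E[V(X_{\theta+g})-V(X_{\theta-g})].\]
Let $Y:=g^\top A^{-1}\theta$, a centered Gaussian with variance at most $\ell^{-4}$. The density of $\N(\pm g,A)$ with respect to $\N(0,A)$ is $\exp(\pm Y-\frac12\mathrm{Var}\,Y)$. So the last expectation is at most
\[\E\big[2\sinh|Y|\cdot|V(X_\theta)|\big]\le\frac{\E_\pi|V|}{2\ell}+2\norm g\,\E\Big(2\sinh|Y|-\frac1{2\ell}\Big)_+\le\frac{s_\pi(g)}{2\ell}\le\frac12,\]
because the expected positive part is $e^{-\Omega(\ell^2)}\le\frac r{4\ell}$. This proves \eqref{eq:old}.

\paragraph{Counting.} The function $\psi$ is chosen before the observation, and posteriors form a martingale. Thus the conditional expectation of $\mathcal L(\pi')$ is $\mathcal L(\pi)=\W(\pi,A)$. Telescoping with \eqref{eq:new} and \eqref{eq:old}, the expected number of old updates is at most $2\sqrt d+4\ell^2\cdot O(d\ell^5)$.
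\end{proof}

We next build the norm in which we perturb our queries. For $H\succeq I$, let
\[\Psi(\pi,H):=\min_c\E_\pi\sqrt{1+\norm{X-c}_H^2}.\]
With $c$ the minimizer and $\tau:=r^2/d$, put
\[\rho(u):=\sqrt{1+\norm{u-c}_H^2},\qquad M:=\tau I+\E_\pi\frac{(X-c)(X-c)^\top}{\rho(X)}.\]
We say $H$ \emph{fits} $\pi$ if $M\succeq d^{-1/2}H^{-1}$. The procedure $\textsc{Fit}(\pi,H)$ repeats the following until $H$ fits $\pi$: pick $a$ with $a^\top H^{-1}a=1$ and $a^\top Ma<d^{-1/2}$, add $aa^\top$ to $H$, and recompute $c$ and $M$.

\begin{lemma}[Fitted norms]\label{lem:fit}
The following hold.
\begin{enumerate}
\item Start from $H=I$, and alternate calls to $\textsc{Fit}$ with observations. Then $H$ changes $O(d\ell)$ times in total, and at any stopping time $\E\norm{X-z_\pi}_H=O(\ell\sqrt d)$.
\item If $H$ fits $\pi$, then $\xi\sim\N(0,\sigma^2H^{-1})$ lies in $\frac18Z_\pi$ with probability at least $0.95$.
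\end{enumerate}
\end{lemma}
\begin{proof}
For Item 1, each added vector has $\norm a^2\le1/\tau$, so Fact~\ref{fact:det} bounds the number of changes. By concavity of the square root, a change raises $\Psi$ by at most $\frac12a^\top Ma\le\frac12d^{-1/2}$. An observation does not raise $\Psi$ in expectation, since $\Psi$ is concave in $\pi$. Initially $\Psi\le\sqrt2$, so $\E\Psi=O(\ell\sqrt d)$ at any stopping time. Finally, $\E_\pi\norm{X-z_\pi}_H\le2\E_\pi\norm{X-c}_H\le2\Psi$.

For Item 2, let $\zeta:=M^{-1}\xi$ and $\omega(u):=\ip\zeta{u-c}/\rho(u)$. Optimality of $c$ gives $\E_\pi\omega(X)=0$, and so
\[\xi=M\zeta=\tau\zeta+\E_\pi[\omega(X)(X-z_\pi)].\]
Consequently, for all unit vectors $g$,
\[|\ip g\xi|\le\tfrac18\E_\pi|\ip g{X-z_\pi}|+\mathcal E,\qquad\mathcal E:=\tau\norm\zeta+2\,\E_\pi\big(|\omega(X)|-\tfrac18\big)_+.\]
It remains to show that $\mathcal E\le r/8$ with probability $0.95$. As $H$ fits $\pi$, we have $\norm{H^{-1/2}M^{-1}H^{-1/2}}\le\sqrt d$. Also $\norm{u-c}_H\le\rho(u)$. So for fixed $u$, the variable $\omega(u)$ is a centered Gaussian with variance at most $\sigma^2d=\ell^{-2}$. Further, $\tau^2\norm\zeta^2\le\tau\xi^\top M^{-1}\xi\le\tau\sqrt d\norm\xi_H^2$, which has mean at most $r^2/\ell^2$. Hence $\E\,\mathcal E\le r/\ell+e^{-\Omega(\ell^2)}\le r/160$, and Markov's inequality applies.
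\end{proof}

\subsection{Algorithm}\label{ssec:alg}

Here and in Section~\ref{ssec:conv} we assume $n\le d^{2/3}$, and set
\[\gamma:=\frac1{\sqrt n},\qquad k:=\lceil16\ell^4\gamma d\rceil,\qquad\lambda:=\sqrt{k\gamma}.\]
These choices ensure
\begin{equation}\label{eq:params}
k\ge16n\qquad\text{and}\qquad\lambda\ell\le\sigma k/4.
\end{equation}

The basic operation is a \emph{probe} (Algorithm~\ref{alg:probe}), which finds a point of one set $K_i$. It starts from a history $\F$, meaning a record of random choices, queries and answers.

\begin{algorithm}[ht]
\caption{$\textsc{Probe}(i,o)$}\label{alg:probe}
\DontPrintSemicolon
\textbf{Input:} history $\F$ with posterior $\pi$ and mean $z$, matrix $H$ fitting $\pi$, offset $o\in\frac18Z_\pi$\;
Draw independent $\xi_1,\dots,\xi_\ell\sim\N(0,\sigma^2H^{-1})$\;
Round $0$: query $\Or_i$ at $z+o$, and at $z+o+\xi_t$ for every $t$ with $\xi_t\in\frac18Z_\pi$\;
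\lIf{all these queries are accepted}{declare the probe \emph{clean} and \Return $p:=z+o$}
Declare the probe \emph{dirty}\;
\Repeat{$p$ is accepted}{Next round: query $\Or_i$ at $p:=\E[X\mid\F,\text{ the transcript of this probe so far}]$\;}
\Return $p$\;
\end{algorithm}

A probe terminates, because rejecting a posterior mean shrinks the finite support of the posterior. Its output lies in $K_i$. Let $R$ be its number of rounds containing a rejection, so that it makes at most $\ell+1+R$ queries. Let $D:=(p-z)\dirty$.

The main method (Algorithm~\ref{alg:main}) runs in epochs, and $H_j$ denotes the value of $H$ when epoch $j$ starts. In epoch $j$, we call a prospective probe \emph{settled} if, conditionally on the current history,
\begin{align}
\E R&\le1/\ell,\tag{S1}\label{s1}\\
\E\big[|\ip g{X-z}|\dirty\big]&\le2s_\pi(g)/\ell\quad\text{for all }g,\tag{S2}\label{s2}\\
\E\min(\norm D_{H_j},\lambda)^2&\le\gamma.\tag{S3}\label{s3}
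\end{align}
Since the prior is known, checking these conditions takes no queries.

\begin{algorithm}[ht]
\caption{$\textsc{Feasibility-Solve}$}\label{alg:main}
\DontPrintSemicolon
$H\gets I$\;
\For{$1\le j\le\ell$}{
$H_j\gets H$, $y_j\gets0$, $N_j\gets0$, and $e_i\gets0$ for all $i\in[n]$\;
\While{this epoch has had fewer than $k$ passes}{
$\pi\gets$ the posterior given the full history, $z\gets z_\pi$, $H\gets\textsc{Fit}(\pi,H)$\;
$o_i\gets\arg\min_{o\in\frac18Z_\pi}\norm{e_i+o}_{H_j}$ for all $i\in[n]$\;
\eIf{$\textsc{Probe}(i,o_i)$ is not settled for some $i$}{
\emph{Solo step:} run one such probe\;
}{
\emph{Pass:} run $\textsc{Probe}(i,o_i)$ for all $i$ from the same history, obtaining $p_i$ and $D_i$\;
\If{$\norm{D_i}_{H_j}\le\lambda$ for all $i$}{
\emph{Keep} the pass: $y_j\gets y_j+z$, $N_j\gets N_j+1$, and $e_i\gets e_i+p_i-z$ for all $i$\;}
}}}
\Return $\bar z:=\sum_j2^jy_j\big/\sum_j2^jN_j$\;
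\end{algorithm}

The probes of a pass do not use one another's answers, and their transcripts join the history when the pass ends. Each of them therefore has the conditional law that appears in \eqref{s1}--\eqref{s3}.

\subsection{Convergence analysis}\label{ssec:conv}

\begin{lemma}[Query bound]\label{lem:cost}
With probability at least $0.9$, Algorithm~\ref{alg:main} terminates after $O(\ell^6d\sqrt n+\ell^9d)$ queries.
\end{lemma}
\begin{proof}
There are at most $\ell k$ passes. By \eqref{s1}, they use at most $\ell kn(\ell+2)=O(\ell^6d\sqrt n)$ queries in expectation. We classify each solo step by the first condition it violates.

\paragraph{Violations of \eqref{s1}.} Consider the filtration with one step for each pass and one step for each round of a solo probe. Every query in such a round lies in $z_\pi+\frac14Z_\pi$, where $\pi$ is the posterior before the round. By Lemmas~\ref{lem:reject} and~\ref{lem:info}, the sum of $R$ over all solo steps has expectation $O(d\ell^7)$. So the expected number of steps violating \eqref{s1} is $O(d\ell^8)$.

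\paragraph{Violations of \eqref{s2}.} Here \eqref{s1} holds, so the probe is dirty with probability $q\le1/\ell$. Let $g$ violate \eqref{s2}, and let $V:=\ip g{X-z}$. Then
\[\E|V|-\E\big[|V|\bigm|\text{clean}\big]=\frac{\E[|V|\dirty]-q\,\E|V|}{1-q}\ge\frac{s_\pi(g)}\ell.\]
Consider the filtration in which each solo step first reveals only whether its probe is clean, and then reveals the rest. By the display, the first of these two updates is informative with probability at least $1-q\ge\frac12$. By Lemma~\ref{lem:info}, the expected number of these steps is $O(d\ell^7)$.

\paragraph{Violations of \eqref{s3}.} Fix an epoch $j$. Let $z$ and $z'$ be the posterior means before and after a dirty solo probe. Then $\norm D_{H_j}^2\le2\norm{z'-z}_{H_j}^2+2\norm{z'-p}_{H_j}^2$. Here $z'-z$ is the increment of the posterior mean over the whole probe, and $z'-p$ is its increment over the last round.

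Apply Fact~\ref{fact:mart} in the norm $\norm\cdot_{H_j}$ to the posterior mean minus its value at the start of the epoch, once indexed by steps and once by rounds. Item 1 of Lemma~\ref{lem:fit} lets us take $\Lambda=O(\ell\sqrt d)$. So for some $Q=O(\ell^4d)$, the sum of $\norm D_{H_j}^2$ over the solo steps of the epoch is at most $Q$, except with probability $\frac1{20\ell}$.

Let $n_j$ count the violations of \eqref{s3} in epoch $j$ that begin while this running sum is at most $Q$. Their values of $\min(\norm D_{H_j},\lambda)^2$ total at most $Q+\lambda^2$, and each has conditional mean above $\gamma$. Thus $\E n_j\le(Q+\lambda^2)/\gamma=O(\ell^4d\sqrt n)$. With probability at least $0.95$, the $n_j$ count all violations of \eqref{s3} in all epochs.

\medskip
Each solo step makes at most $\ell+1+R$ queries. Summing the above expectations and applying Markov's inequality completes the proof.
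\end{proof}

\begin{lemma}[Errors and margins]\label{lem:err}
With probability at least $0.9$, the following hold for every $i\in[n]$ and every completed epoch $j$.
\begin{enumerate}
\item At the end of the epoch, $\norm{e_i}_{H_j}\le\sigma k/4$.
\item At least $k/2$ passes of the epoch are kept and have a clean $i$th probe.
\item In each such pass, $\{u:\norm{u-p_i}_H\le\sigma\}\subseteq K_i$, where $H$ is the matrix used in that pass.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$ and $j$, and drop the subscript $i$ from $e_i$, $o_i$ and $D_i$. Condition on the history before a pass, when all probes are settled.

\paragraph{Proof of Item 2.} By \eqref{s3} and \eqref{eq:params}, the pass is discarded with probability at most $n\gamma/\lambda^2=n/k\le\frac1{16}$. By \eqref{s1}, the probability $q$ that it is kept with a clean $i$th probe is at least $\frac78$. By Azuma's inequality, Item 2 fails with probability $e^{-\Omega(k)}$.

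\paragraph{Proof of Item 1.} We first show that the offset can cancel the drift $\beta:=\E[D\mathbf 1_{\mathrm{kept}}]$. For a unit vector $g$, let $M_t$ be the conditional expectation of $\ip g{X-z}\dirty$ given rounds $0,\dots,t$ of the $i$th probe. Then $|\ip gD|\le\sup_t|M_t|\le2$. Integrating the first bound of Fact~\ref{fact:mart} and using \eqref{s2},
\[|\ip g\beta|\le\E|\ip gD|\le\frac r{32}+\frac{2s_\pi(g)}\ell\log\frac{64}r\le\frac{s_\pi(g)}{16}.\]
Hence $-\beta/q\in\frac18Z_\pi$, and the choice of $o$ gives $\norm{e+o}_{H_j}\le\norm{e-\beta/q}_{H_j}$. By \eqref{s3}, we also have $\norm\beta_{H_j}^2\le\E[\norm D_{H_j}^2\mathbf 1_{\mathrm{kept}}]\le\gamma$. In particular, $\norm{\beta/q}_{H_j}\le\lambda$.

Let $\Phi(e):=\cosh(\norm e_{H_j}/\lambda)$. Since $\nabla^2\Phi\preceq\lambda^{-2}\Phi H_j$, every $v$ with $\norm v_{H_j}\le\lambda$ satisfies
\[\Phi(e+v)\le\Phi(e)+\ip{\nabla\Phi(e)}v+\frac{2\norm v_{H_j}^2}{\lambda^2}\Phi(e).\]
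A kept pass replaces $e$ by $e+o$ if the probe is clean, and by $e+D$ if it is dirty. In the first case we use $\Phi(e+o)\le\Phi(e-\beta/q)$. The linear terms then cancel in expectation, and the new error $e'$ satisfies
\[\E\Phi(e')\le\Phi(e)\Big(1+\frac{2(\gamma/q+\gamma)}{\lambda^2}\Big)\le\Phi(e)\Big(1+\frac5k\Big).\]
Solo steps do not change $e$. So $\E\Phi\le\exp(5)$ at the end of the epoch, and $\norm e_{H_j}\le\lambda\ell\le\sigma k/4$ except with probability $2\exp(5-\ell)$.

\paragraph{Proof of Item 3.} Condition also on the instance. Suppose $K_i$ does not contain the $H$-ball of radius $\sigma$ around $z+o$. Then some halfspace meets this ball and misses $K_i$. Each point $z+o+\xi_t$ lies in that halfspace with probability at least $\Pr[\N(0,1)\ge1]>0.15$. By Item 2 of Lemma~\ref{lem:fit}, it is queried and rejected with probability at least $0.1$. So the probe is clean with probability at most $0.9^\ell$.

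\medskip
A union bound over all sets, epochs and passes finishes the proof, as $n\ell k\le\poly(d,\ell)$ and $C_0$ is large.
\end{proof}

\subsection{Main result}\label{ssec:main}

It remains to absorb the error of each epoch into the margins of the epoch before it.

\begin{theorem}\label{thm:feas}
For all $n$ and $d$, there is a randomized algorithm which makes $\tO(d\sqrt n+nd^{2/3})$ queries and, under Assumption~\ref{ass:feas}, returns a point within distance $\eps$ of every $K_i$ with probability at least $\frac23$.
\end{theorem}
\begin{proof}
First let $n\le d^{2/3}$. By Lemma~\ref{lem:yao}, it suffices to treat a Bayesian instance. Run Algorithm~\ref{alg:main}, stopping it if it would exceed the bound of Lemma~\ref{lem:cost}. The conclusions of Lemmas~\ref{lem:cost} and~\ref{lem:err} both hold with probability at least $0.8$, and we work on this event.

Fix $i$. Let $e^{(j)}$ be the final value of $e_i$ in epoch $j$, and let $e^{(\ell+1)}:=0$. The vector $y_j+e^{(j)}$ is the sum of the $N_j$ points $p_i\in K_i$ from the kept passes of epoch $j$. For $j<\ell$, the matrices used in this epoch satisfy $H\preceq H_{j+1}$. So at least $k/2$ of these points stay in $K_i$ under any move of $H_{j+1}$-norm at most $\sigma$. Since $\norm{2e^{(j+1)}}_{H_{j+1}}\le\sigma k/2$, we may spread $-2e^{(j+1)}$ evenly over them. By convexity,
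\[y_j+e^{(j)}-2e^{(j+1)}\in N_jK_i\quad\text{for all }j\in[\ell].\]
Multiplying by $2^j$ and summing, the errors telescope:
\[\bar z+\frac{2e^{(1)}}{\sum_j2^jN_j}\in K_i.\]
As $H_1=I$ and $N_\ell\ge k/2$, we get $\dist(\bar z,K_i)\le\sigma2^{-\ell}\le r$.

For $n>d^{2/3}$, split the sets into $m:=\lfloor d^{2/3}\rfloor$ groups of size at most $\lceil n/m\rceil$, and replace each group by its intersection. The total cost is $\lceil n/m\rceil\cdot\tO(d\sqrt m)=\tO(nd^{2/3})$.
\end{proof}

\section{Finite sum optimization}\label{sec:fs}

We return to \eqref{eq:fs}. A query $(i,x)$ with $x\in\B$ returns $f_i(x)$ and a subgradient of $f_i$ at $x$. Let $x_\star$ be a minimizer and $F_\star:=F(x_\star)$. After $n$ queries we may assume that $f_i(0)=0$ for all $i$, so $|f_i|\le1$ on $\B$.

\subsection{Setup}

For a level $v\in\R$, define subsets of $\R^{d+n}$ by
\[K_i(v):=\Big\{(x,t):\norm x\le1,\ f_i(x)\le t_i,\ \frac1n\sum_{j\in[n]}t_j\le v\Big\}.\]
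One query to $f_i$ implements a separation oracle for $K_i(v)$.

\begin{lemma}\label{lem:lift}
Let $0<\eta\le\frac12$. If $v\ge F_\star+4\eta$, then $\bigcap_iK_i(v)$ contains a ball of radius $\eta$ inside $4\sqrt n\,\B$. For any $v$, if $(x,t)$ is within distance $\eta$ of every $K_i(v)$, then the projection $\hat x$ of $x$ onto $\B$ has $F(\hat x)\le v+3\eta$.
\end{lemma}
\begin{proof}
Center the ball at $x_0:=(1-\eta)x_\star$ and $t_i:=f_i(x_0)+2\eta$. Its points $(x',t')$ satisfy $\norm{x'}\le1$, $f_i(x')\le f_i(x_0)+\eta\le t_i'$, and $\frac1n\sum_jt_j'\le F(x_0)+3\eta\le v$. For the second claim, projection is nonexpansive and $f_i$ is $1$-Lipschitz, so $f_i(\hat x)\le t_i+2\eta$ for each $i$. Also $\frac1n\sum_jt_j\le v+\eta$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:fs}
For all $n$, $d$ and $\eps\in(0,\frac12]$, there is a randomized algorithm for \eqref{eq:fs} which makes $\tO(d\sqrt n+nd^{2/3})$ queries and returns $x\in\B$ with $F(x)\le F_\star+\eps$ with probability at least $\frac23$.
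\end{theorem}
\begin{proof}
First let $n\le d^{2/3}$, and put $\eta:=\eps/8$. To test a level $v$, scale the sets $K_i(v)$ by $1/(4\sqrt n)$ and run the algorithm of Theorem~\ref{thm:feas} with accuracy $\eta/(4\sqrt n)$. The dimension is at most $2d$. Repeat this $O(\log\frac1\eps)$ times, evaluating $F(\hat x)$ after each run with $n$ queries. By Lemma~\ref{lem:lift}, if $v\ge F_\star+4\eta$, the test finds a point with $F(\hat x)\le v+3\eta$, except with probability $\eps/100$.

Bisect the interval $[-1,0]$, lowering its upper end exactly when the test finds such a point. Stop at an interval $[v_-,v_+]$ of length at most $\eta$. With probability at least $\frac23$ no test fails, so $v_-<F_\star+4\eta$. We also hold a point (possibly $0$) of value at most $v_++3\eta\le F_\star+8\eta$.

For $n>d^{2/3}$, split $[n]$ into $m:=\lfloor d^{2/3}\rfloor$ groups $I$ of size at most $2n/m$. The functions $\frac m{2n}\sum_{i\in I}f_i$ are $1$-Lipschitz and average to $F/2$. Applying the first case to them costs $\frac{2n}m\cdot\tO(d\sqrt m)=\tO(nd^{2/3})$ queries.
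\end{proof}

\begin{corollary}
The bound of Theorem~\ref{thm:fs} also holds for minimizing $\max_if_i$ over $\B$. Further, suppose each $f_i$ is convex and $L$-smooth on $\R^d$, $F$ is $\mu$-strongly convex, and $F(0)-\min F\le\eps_0$. Then an $\eps$-minimizer over $\R^d$ can be found with probability at least $\frac23$ using $(d\sqrt n+nd^{2/3})\cdot\mathrm{polylog}\frac{ndL\eps_0}{\mu\eps}$ queries.
\end{corollary}
\begin{proof}
For the maximum, use the same bisection with the sets $\{x\in\B:f_i(x)\le v\}$. For the smooth case, the minimizer has norm at most $R_0:=\sqrt{2\eps_0/\mu}$. Adding $\ip{\nabla F(0)-\nabla f_i(0)}x$ to each $f_i$ preserves $F$ and makes every summand $2LR_0$-Lipschitz on $R_0\B$. Now rescale and apply Theorem~\ref{thm:fs}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $n\ge2$, and $d$ exceeds a large absolute constant. Notation is local to each proof.

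\subsection{Deterministic algorithms}

\begin{theorem}\label{thm:det}
Every deterministic algorithm that solves \eqref{eq:fs} to accuracy $1/(nd^3)$ makes $\Omega(nd/\log d)$ queries in the worst case.
\end{theorem}
\begin{proof}
Let $\delta:=d^{-3}$, $s:=\lceil15\log d\rceil$ and $k:=\lfloor cd/\log d\rfloor$, for a small constant $c$. Suppose the algorithm uses $k$ rounds of $\lfloor n/2\rfloor$ queries. We build each $f_i$ as a growing maximum of affine pieces, and answer with the current functions, repeating the old answer to a repeated query. Initially every $f_i$ has the piece $0$. For a unit vector $v_0$, the function $f_1$ also has the piece $\frac12((k+1)^{-1/2}-\ip{v_0}x)$.

\paragraph{Construction.} We maintain a subspace $V$, initially $\R^d$. Let $Q_i$ be the set of queries made to $f_i$ so far. Let $B_i$ be the compression to $V$ of $I+\delta^{-2}\sum_{x\in Q_i}xx^\top$, and let $P_i:=I-B_i^{-1}$, as an operator on $V$. When round $j$ starts, we will have $v_{j-1}\in V$ and $\sum_iP_i\preceq\frac n4I$.

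After round $j$, consider the indices $i$ that were not queried in this round and have $|Q_i|\le4k$. There are at least $3n/8$ of them, so the average of their $P_i$ is at most $\frac23I$. Set $u_0:=v_{j-1}$. For $l\in[s]$, since $P_i^2\preceq P_i$, we can pick such an index $i_l$ for which $u_l:=P_{i_l}u_{l-1}$ has $\norm{u_l}^2\le\frac23\norm{u_{l-1}}^2$. Let $w_l:=u_{l-1}-u_l=B_{i_l}^{-1}u_{l-1}$. Then $w_l^\top B_{i_l}w_l\le1$, and so
\begin{equation}\label{eq:split}
v_{j-1}=\sum_{l\in[s]}w_l+u_s,\qquad\norm{u_s}\le\delta,\qquad\norm{w_l}\le1,\qquad|\ip{w_l}x|\le\delta\ \text{ for }x\in Q_{i_l}.
\end{equation}
Remove the directions $v_{j-1},w_1,\dots,w_s$ from $V$, by passing to their orthogonal complement. Then, while some unit $e\in V$ has $\sum_ie^\top P_ie>n/4$, remove $e$ too. Choose a unit vector $v_j\in V$ orthogonal to $Q_{i_1},\dots,Q_{i_s}$ and, if $j=k$, to the output $\hat x$. For each $l$, add to $f_{i_l}$ the $1$-Lipschitz piece
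\[\tfrac12\big(\ip{w_l}x-\ip{w_l}{v_{j-1}}\ip{v_j}x-\delta\big).\]
By \eqref{eq:split}, this piece is nonpositive on $Q_{i_l}$, so all earlier answers remain valid.

\paragraph{Dimension count.} The quantity $\sum_i\log\det B_i$ is nonnegative and starts at $0$. A query raises it by at most $\log(1+\delta^{-2})\le7\log d$. Removing a unit vector $e$ changes it by $\sum_i\log(e^\top B_i^{-1}e)\le-\sum_ie^\top P_ie\le0$. So the while loops remove at most $14k\log d$ directions in total. Each $v_j$ is therefore subject to $O(k\log d)<d$ linear conditions, and exists.

\paragraph{The output fails.} The $v_j$ are orthonormal, and each $w_l$ from round $j$ is orthogonal to all of them except $v_{j-1}$. Thus all pieces are nonpositive at $(k+1)^{-1/2}\sum_{j=0}^kv_j$, and $F_\star=0$. If $F(\hat x)\le\delta/n$, then every piece is at most $\delta$ at $\hat x$. Summing the pieces of round $j$ and using \eqref{eq:split} gives $\ip{v_{j-1}-v_j}{\hat x}\le(3s+2)\delta$. Since $\ip{v_k}{\hat x}=0$,
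\[(k+1)^{-1/2}-2\delta\le\ip{v_0}{\hat x}\le k(3s+2)\delta=O(d^{-2}),\]
which is a contradiction.
\end{proof}

\subsection{Randomized algorithms}

\begin{theorem}\label{thm:rand}
Let $k$ be an integer with $2\le k\le\frac1{64}\sqrt{d/\log(nd)}$, and let $L:=16nk^2$. There is a distribution over convex, $L$-smooth $f_1,\dots,f_n$ on $\R^d$ with the following property. For $F:=\frac1n\sum_if_i+\frac12\norm\cdot^2$, the output $x$ of any algorithm making at most $nk/80$ queries satisfies $F(x)-\min F\ge\frac12(F(0)-\min F)$ with probability at least $\frac34$. Consequently, \eqref{eq:fs} requires $\tOm(n\sqrt d)$ queries at some accuracy $1/\poly(n,d)$.
\end{theorem}
\begin{proof}
Let $\delta:=4\sqrt{\log(nd)/d}$, so $k\delta\le\frac1{16}$, and let $a:=32k\delta$. Draw uniformly random orthonormal vectors $v_1,\dots,v_k$. Draw $\iota_2\in[n]$ uniformly, and each $\iota_{j+1}$ uniformly from $[n]\setminus\{\iota_j\}$. Write $x_j:=\ip{v_j}x$. For $t\in[k]$, define
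\begin{gather*}
W_t:=\mathrm{conv}\big(\B\cup\{v_j/\delta:j\le t\}\big),\qquad C_j:=\{x:x_{j-1}-x_j\le2\delta\},\\
K_i^t:=W_t\cap\bigcap_{2\le j\le t,\ \iota_j=i}C_j,\qquad f_i^t(x):=\frac L2\dist(x,K_i^t)^2-kax_1.
\end{gather*}
The instance is $f_i:=f_i^k$.

\paragraph{Good points correlate with $v_k$.} The point $a\sum_jv_j$ lies in every $K_i^k$, as $ka\delta\le1$. So $\min F\le-ka^2/2$, while $F(0)=0$. We claim that $x_k\le\delta\norm x$ implies $F(x)\ge-ka^2/4$. If $\norm x\ge2ka$, then $F(x)\ge0$. Otherwise $x_k\le a/8$, so $x_1\le\frac{3a}{16}+b$, where $b:=\sum_{j\ge2}(x_{j-1}-x_j-2\delta)_+$. The halfspaces assigned to any one summand have orthogonal normals, so $\sum_i\dist(x,K_i^k)^2\ge b^2/(2k)$. Hence $F(x)\ge4kb^2-ka(\frac{3a}{16}+b)\ge-ka^2/4$.

\paragraph{Simulation.} Consider a simulated run with a stage counter $t$, initially $1$. On query $(i,x)$, increment $t$ if $t<k$ and $i=\iota_{t+1}$, and then answer with $f_i^t$. Let $p$ be the projection of $x$ onto $K_i^t$. The origin is interior to all the sets involved. So $x-p$ is the sum of a normal $y$ to $W_t$ at $p$ and normals to the halfspaces of $K_i^t$ at $p$.

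Given the algorithm's randomness, the indices $\iota$ and $v_1,\dots,v_t$, each later $v_j$ is uniform on a sphere in a subspace of dimension at least $d/2$. The component of $p$ in that subspace has norm at most $1$. So for $j>t$, each of the bounds $|\ip{v_j}y|\le\delta\norm y$ and $|p_j|\le\delta$ fails with probability at most $2e^{-d\delta^2/4}=2(nd)^{-4}$.

Suppose these bounds hold. Since $\ip yp\ge\norm y$, the vector $y$ is also normal to $W_k$ at $p$. Also $p\in C_j$ for $j\ge t+2$, and $C_{t+1}$ is not assigned to $i$. Thus $p$ is the projection of $x$ onto $K_i^k$, and the simulated answer is the true one. Likewise, an output produced before stage $k$ has $x_k\le\delta\norm x$, except with probability $2(nd)^{-4}$. All these failure probabilities sum to less than $\frac1{20}$.

\paragraph{Counting stages.} In stage $t$, the simulated answers do not depend on $\iota_{t+1}$ until it is queried. So the stage ends within $n/20$ queries with probability at most $\frac1{10}$. To reach stage $k$ within $nk/80$ queries, at least half of the $k-1$ stages must end this quickly. By Markov's inequality, this has probability at most $\frac15$.

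\medskip
For the last claim, take the largest allowed $k$, add $\frac12\norm\cdot^2$ to each summand, restrict to $2ka\B$ and rescale. If no $k$ is allowed, then $d=O(\log(nd))$ and the bound $\Omega(n)$ suffices. It follows by making one random summand a linear function of random sign, and the rest zero.
\end{proof}

Theorem~\ref{thm:rand} also shows that the accelerated rate $\tO(n+\sqrt{n\kappa})$ of \cite{All17,JST22} is optimal, up to logarithms, as soon as $d\gtrsim(\kappa/n)\log(nd)$.

\subsection{Minimax finite sums}

Finally, we consider the following case of the minimax finite sums of \cite{JST22}, where $b$ is a known unit vector and a query returns the value and gradient of one summand:
\begin{equation}\label{eq:mm}
\min_{x\in\R^d}\max_{y\in\R^d}\ \frac1n\sum_{i\in[n]}y^\top(A_ix-b)+\frac\mu2\norm x^2-\frac\mu2\norm y^2.
\end{equation}
We use a weak form of the linear system lower bound of Braverman, Hazan, Simchowitz and Woodworth. They derive it, by inverse iteration, from the hardness of estimating the least eigenvalue of a Wishart matrix. The constant success probability is immaterial, since residuals can be checked.

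\begin{fact}[\cite{BHSW20}]\label{fact:ls}
There is a constant $C\ge1$ such that the following task needs $d/\mathrm{polylog}(d)$ matrix-vector products, even with randomization. Given a unit vector $b$ and access to a symmetric $A$ with $d^{-3}I\preceq A\preceq I$, output $x$ with $\norm{x-A^{-1}b}\le d^{-C}$ with probability at least $\frac12$.
\end{fact}

\begin{theorem}\label{thm:mm}
There are $\mu,\eps\ge1/\poly(d)$ and $L\le\poly(n,d)$ such that the following holds. Any randomized algorithm that solves \eqref{eq:mm} to duality gap $\eps$ with probability at least $\frac23$, whenever all $\norm{A_i}\le L$, makes $\tOm(nd)$ queries.
\end{theorem}
\begin{proof}
Let the algorithm make $T$ queries, and let $(A,b)$ be as in Fact~\ref{fact:ls}. Set $\mu:=d^{-C-5}$ and $\eps:=\mu d^{-2C}/8$. If $\frac1n\sum_iA_i=A$, the saddle point has $x_\star=(A^2+\mu^2I)^{-1}Ab$, which is within $\mu^2d^9\le d^{-C}/2$ of $A^{-1}b$. By strong convexity, duality gap $\eps$ then gives $\norm{x-A^{-1}b}\le d^{-C}$.

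Let $G_1,\dots,G_n$ have independent $\N(0,\tau^2)$ entries, where $\tau:=50n\sqrt d$, and let $\bar G$ be their mean. Let $j\in[n]$ be uniform and independent. Consider two inputs, both averaging to $A$:
\[A_i:=A+G_i-\bar G,\qquad A_i':=nA\mathbf 1_{i=j}+G_i-\bar G.\]
Given $j$, these are isotropic Gaussians on the same affine subspace, with means at Frobenius distance at most $n\sqrt d$. Their total variation distance is therefore at most $0.01$.

With probability at least $0.99$, all $\norm{A_i}\le L:=1+10\tau d\sqrt n$. The first input is independent of $j$, so on it summand $j$ receives more than $20T/n$ queries with probability at most $0.05$. Hence, on the second input, the algorithm succeeds with at most $20T/n$ queries to summand $j$ with probability at least $\frac23-0.07>\frac12$. Such a run can be simulated with $40T/n$ products with $A$, and Fact~\ref{fact:ls} gives the claim.
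\end{proof}

\end{document}
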